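\documentclass[a4paper,11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\ct}{\operatorname{ct}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\title{Fredholm determinants, sums over partitions, and the exact instanton expansion of the ABJM and $N_f$ matrix models with general R-charges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all instanton corrections to the three-sphere partition function of ABJM theory with two R-charge (imaginary mass) parameters. For every integer level and almost all charges, we prove that the grand partition function equals a Fourier series built from an explicit convergent sum over four partitions. Only the four worldsheet instantons enter this sum. The partition function at each finite rank is therefore a convergent series of Airy functions. For all remaining charges, including the superconformal ones, we prove that the poles of the sum cancel and that its limit gives the asymptotic expansion to all exponential orders. The same results hold for the $N_f$ matrix model.
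\end{abstract}

\tableofcontents

\section{Introduction}

Supersymmetric localization reduces the three-sphere partition function $Z(N)$ of the ABJM theory of $N$ M2-branes to a finite-dimensional integral \cite{KWY}. Mari\~no and Putrov \cite{MP} found that the generating series of these integrals is a Fredholm determinant,
\begin{equation}
\Xi(\kappa)=\sum_{N\ge0}Z(N)\kappa^N=\det(1+\kappa\rho).
\end{equation}
At large $N$ one expects an Airy function \cite{FHM,MP}, corrected by exponentially small terms that are interpreted as M2-brane instantons.

For the superconformal theory at level $k$, with $\kappa=e^\mu$, the corrections come in two families: worldsheet instantons $e^{-4\mu/k}$ and membrane instantons $e^{-2\mu}$. Their first coefficients were fitted to exact data in \cite{HMO}. An all-order answer was conjectured in \cite{HMMO} and extended to toric geometries in \cite{GHM}. It combines the topological string on local $\mathbb P^1\times\mathbb P^1$ with its Nekrasov--Shatashvili limit. An analytic approach based on functional relations is developed in \cite{BKT}.

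We study the deformation of this problem by R-charges. It is described by the operator
\begin{equation}\label{eq:rho}
\rho=f(x)^{1/2}g(p)f(x)^{1/2},\qquad
f(x)=\frac{e^{-a_1x}}{(1+e^{-x})^{\ell}},\qquad
g(p)=\frac{e^{-a_2p}}{1+e^{-p}},
\end{equation}
on $L^2(\mathbb R)$, where $[x,p]=i\hbar$ and $\hbar=2\pi k$. Here $k,\ell$ are positive integers, $0<a_1<\ell$ and $0<a_2<1$. This is the operator \cite[(2.16)]{Nos15} for the $(\ell,1)$ quiver. The case $\ell=1$ is ABJM theory, and the case $k=1$ is the $N_f$ matrix model with $N_f=\ell$. The superconformal point is $a_1=\ell/2$, $a_2=1/2$.

Nosaka \cite{Nos15} computed the Airy approximation for \eqref{eq:rho} and the small $k$ expansion of the membrane instantons, and left the worldsheet instantons open. In the ABJM case, the leading worldsheet corrections were later extracted from finite $N$ data \cite{Nos24}. Recent works study the instantons of the deformed theory through its quantum curve \cite{HY} and in eleven dimensions \cite{BGPS,M2}. The all-order formulas of \cite{HMMO,GHM} do not cover general charges, because the Newton polygon of $\rho^{-1}$ is then not a lattice polygon. To our knowledge, no all-order formula has been established for them.

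We find and prove such a formula in Theorem~\ref{thm:main}. It is a loop of four two-leg topological vertices \cite{AKMV}, each with its own value of $q$, joined with irrational framings. There is no Nekrasov--Shatashvili part. The formula is an identity of holomorphic functions on $|\kappa|>1$, valid for almost all charges. Theorem~\ref{thm:res} gives the complete asymptotic expansion for all other charges. The overall constant in Theorem~\ref{thm:main} is fixed by $Z(0)=1$; we do not prove the closed form conjectured for it in \cite{Nos15}.

The proof combines several known techniques. We express a ratio of two determinants through special values of a solution of a linear problem. This goes back to Jost and Pais \cite{JP}; rank-one arguments of this kind are used for related kernels in \cite{TW} and for $q$-difference Widom determinants in \cite[Section 4]{Gav}. Our local solutions are built from Faddeev's quantum dilogarithm \cite{Fad}, which was applied to mirror curves in \cite{KM}. We glue them by an analogue of the decomposition of a polygon into its vertex cones \cite{Bri}. The gluing equations are solved with the fermionic form of the topological vertex \cite{ORV,ADKMV}.

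\subsubsection*{Structure of the paper}
Section~\ref{sec:results} defines the sum over partitions and states the two theorems. Section~\ref{sec:linear} relates $\Xi$ to a linear difference system. Section~\ref{sec:param} solves this system near each corner of the Fermi surface, and Section~\ref{sec:glue} assembles the four pieces into an exact solution. Section~\ref{sec:fock} solves the gluing equations and proves Theorem~\ref{thm:main}. Section~\ref{sec:res} proves Theorem~\ref{thm:res}. Section~\ref{sec:disc} lists what remains open.

\section{The sum over partitions}\label{sec:results}

This section introduces the series \eqref{eq:Z}, states the exact formula \eqref{eq:main} and its limiting form \eqref{eq:asympt}, and proves that the series converges.

\subsection{Notation and results}
The index $j$ is always taken modulo $4$. Put $a_3=\ell-a_1$, $a_4=1-a_2$, and
\begin{equation}
\ell_j=a_{j-1}+a_{j+1},\qquad
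\omega_j=\frac1{ka_{j-1}a_j},\qquad
q_j^{\,s}=e^{2\pi is/(ka_j)},\qquad
v_{j,n}=\frac{\ell_j}{q_j^{n/2}-q_j^{-n/2}}.
\end{equation}
Thus $\ell_1=\ell_3=1$ and $\ell_2=\ell_4=\ell$. The perturbative grand potential is
\begin{equation}
J(\mu)=\frac C3\mu^3+B\mu,\quad
C=\frac1{8\pi^2}\sum_j\omega_j,\quad
B=\frac{\pi^2C}3+B_0,\quad
B_0=\frac{k\ell}{24}-\frac1{24k}\sum_j\frac{\ell_j}{a_j}.
\end{equation}
These are the constants of \cite[(1.12)]{Nos15}. We write $\mathsf A(N)=C^{-1/3}\Ai\big(C^{-1/3}(N-B)\big)$.

For a sequence $\mathbf v=(v_n)_{n\ge1}$, let $s_{\lambda/\xi}(\mathbf v)$ be the skew Schur function with the $n$-th power sum set equal to $v_n$. Let $\ct(\lambda)=\frac12\sum_i\lambda_i(\lambda_i-2i+1)$ be the sum of the contents of $\lambda$. With $\mathbf v_j=(v_{j,n})_n$, define
\begin{equation}\label{eq:Z}
\mathcal Z(\mu)=\sum_{\lambda^1,\dots,\lambda^4}\ \prod_{j=1}^4
\Big[(-e^{-\omega_j\mu})^{|\lambda^j|}\,e^{-2\pi i\omega_j\ct(\lambda^j)}
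\sum_\xi s_{\lambda^j/\xi}(\mathbf v_j)\,s_{\lambda^{j+1}/\xi}(\mathbf v_j)\Big].
\end{equation}
Collecting the terms with $|\lambda^j|=d_j$, we write $\mathcal Z(\mu)=\sum_{d\in\mathbb Z_{\ge0}^4}\mathcal Z_d\,e^{-(d\cdot\omega)\mu}$. Each $\mathcal Z_d$ is a finite trigonometric expression.

\begin{definition}
The charges are \emph{non-resonant} if for every $\alpha>0$ there is $c>0$ such that $|a_j-m/n|\ge ce^{-\alpha n}$ for $j=1,2$ and all integers $m$ and $n\ge1$.
\end{definition}
This holds for almost all $(a_1,a_2)$ and for all pairs of algebraic irrational numbers. The property is preserved by invertible fractional linear maps with rational coefficients. Hence it implies, for all $j$,
\begin{equation}\label{eq:dioph}
\lim_{n\to\infty}|\sin(\pi nka_j)|^{1/n}=\lim_{n\to\infty}\Big|\sin\frac{\pi n}{ka_j}\Big|^{1/n}=1.
\end{equation}

\begin{theorem}\label{thm:main}
Let $k,\ell$ be positive integers and let the charges be non-resonant. Then \eqref{eq:Z} converges absolutely for $\Re\mu>0$, and there is a real constant $A$ such that in this half-plane
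\begin{equation}\label{eq:main}
\Xi(e^\mu)=e^A\sum_{n\in\mathbb Z}e^{J(\mu+2\pi in)}\mathcal Z(\mu+2\pi in).
\end{equation}
For every $N\ge0$, the partition function is the absolutely convergent series
\begin{equation}\label{eq:airy}
Z(N)=e^A\sum_{d\in\mathbb Z_{\ge0}^4}\mathcal Z_d\,\mathsf A(N+d\cdot\omega).
\end{equation}
In particular, $e^{-A}=\sum_d\mathcal Z_d\,\mathsf A(d\cdot\omega)$.
\end{theorem}

The terms of \eqref{eq:Z} with at most one box are
\begin{equation}\label{eq:one}
\mathcal Z(\mu)=1+\sum_{j=1}^4\frac{\ell\,e^{-\omega_j\mu}}{4\sin\frac\pi{ka_{j-1}}\sin\frac\pi{ka_j}}+\dots
\end{equation}
The membrane exponentials $e^{-\mu/a_j}$ of the small $k$ expansion \cite{Nos15} do not appear at integer $k$.

At rational charges the coefficients $\mathcal Z_d$ have poles. For arbitrary $(a_1,a_2)$, consider the nearby charges $(a_1+t,a_2+t)$ and group the terms whose exponents coincide at $t=0$:
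\begin{equation}
\mathcal Z^{[w]}(\mu;t)=\sum_{d:\ d\cdot\omega(0)=w}\mathcal Z_d(t)\,e^{-(d\cdot\omega(t))\mu}.
\end{equation}
This finite sum is meromorphic in $t$ near $0$.

\begin{theorem}\label{thm:res}
Let $k,\ell$ be positive integers and let $a_1\in(0,\ell)$, $a_2\in(0,1)$ be arbitrary. Each $\mathcal Z^{[w]}(\mu;t)$ is holomorphic at $t=0$, where it equals $Y_w(\mu)e^{-w\mu}$ for a polynomial $Y_w$. There is a real constant $A$ such that for every $R>0$, as $N\to\infty$,
\begin{equation}\label{eq:asympt}
Z(N)=e^A\sum_{w\le R}Y_w(-\partial_N)\,\mathsf A(N+w)+O\big(e^{-R\sqrt{N/C}}\big)\,\mathsf A(N).
\end{equation}
\end{theorem}

For example, at the superconformal point the limit of \eqref{eq:one} gives
\begin{equation}
Y_4=\frac{4\mu^2+\mu+1/4}{\pi^2}\quad(k=\ell=1),\qquad
Y_{4/\ell}=-\frac{4\mu+\ell}{2\pi\sin(2\pi/\ell)}\quad(k=1,\ \ell\ge3).
\end{equation}
These agree with the coefficients fitted in \cite{HMO,HO}.

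\subsection{Convergence}
From here until Section~\ref{sec:res}, the charges are non-resonant. Let $\Lambda$ be the Hilbert space in which the Schur functions form an orthonormal basis $|\lambda\rangle$, and let $L|\lambda\rangle=|\lambda|\,|\lambda\rangle$. Let $\alpha_{-n}$ be multiplication by the $n$-th power sum and $\alpha_n$ its adjoint. The operators $\Gamma_\pm(\mathbf v)=\exp\sum_{n\ge1}v_n\alpha_{\pm n}/n$ have matrix elements
\[
\langle\lambda|\Gamma_-(\mathbf v)|\xi\rangle=\langle\xi|\Gamma_+(\mathbf v)|\lambda\rangle=s_{\lambda/\xi}(\mathbf v).
\]
For $0<s<1$, the skew Cauchy identity \cite[I.5, Example 28]{Mac} gives the Hilbert--Schmidt norms
\begin{equation}\label{eq:HS}
\|s^L\Gamma_-(\mathbf v)\|_2^2=\|\Gamma_+(\mathbf v)s^L\|_2^2
=\prod_{n\ge1}\frac1{1-s^{2n}}\ \exp\sum_{n\ge1}\frac{|v_n|^2s^{2n}}{n(1-s^{2n})}.
\end{equation}
Take $s_j=e^{-\omega_j\Re\mu/2}$. By the Cauchy--Schwarz inequality, the sum of the moduli of all terms of \eqref{eq:Z} is at most
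\begin{equation}\label{eq:HSbound}
\prod_j\|s_j^L\Gamma_-(\mathbf v_j)\|_2\,\|\Gamma_+(\mathbf v_j)s_{j+1}^L\|_2.
\end{equation}
This is finite for $\Re\mu>0$ by \eqref{eq:dioph}. So $\mathcal Z$ is holomorphic there and bounded on each half-plane $\Re\mu\ge c>0$. Since $e^{J}$ has Gaussian decay on vertical lines, the function
\begin{equation}\label{eq:R}
\mathcal R(e^\mu)=\sum_{n\in\mathbb Z}e^{J(\mu+2\pi in)}\mathcal Z(\mu+2\pi in)
\end{equation}
is holomorphic in $\kappa=e^\mu$ for $|\kappa|>1$. We have to show that $\mathcal R/\Xi$ is constant.

\section{Linear system and the ratio of determinants}\label{sec:linear}

Here we introduce the difference system \eqref{eq:system}. The result of the section is \eqref{eq:jost}, which compares two values of $\Xi$ by means of any tempered solution.

\subsection{Four representations}
Put $(x_1,x_2,x_3,x_4)=(x,p,-x,-p)$, so that $[x_{j-1},x_j]=i\hbar$. In the \emph{$j$-th representation}, $x_{j-1}$ is multiplication by $y$ and $x_j=-i\hbar\partial_y$. Thus $e^{\alpha x_j}h(y)=h(y-i\hbar\alpha)$. The second representation is the usual one. We pass from the $j$-th to the $(j-1)$-th by the Fourier transform
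\begin{equation}\label{eq:FT}
h(y)\mapsto(2\pi\hbar)^{-1/2}\int e^{iyy'/\hbar}h(y')\,dy',
\end{equation}
whose fourth power is the identity.

A \emph{monomial} is a product of operators $e^{\alpha x_j}$ with real $\alpha$. Let $\mathcal G$ be the span of the functions $e^{-y^2/2\hbar+cy}$, $c\in\mathbb C$. It is preserved by \eqref{eq:FT} and by monomials, so these act on the space $\mathcal G'$ of all antilinear functionals on $\mathcal G$. A distribution $h$ of at most exponential growth defines an element of $\mathcal G'$. It is determined by this element, which gives the Fourier transform of $e^{-y^2/2\hbar}h$.

Define
\begin{equation}
X_j=(-1)^{j-1}e^{-x_j},\qquad F_j=e^{a_jx_j}(1+X_j)^{\ell_{j+1}}.
\end{equation}
Then $F_1=F_3=1/f(x)$ and $F_2=-F_4=e^{a_2p}-e^{-a_4p}$. Because $k$ and $\ell$ are integers,
\begin{equation}\label{eq:comm}
X_{j-1}X_j=X_jX_{j-1},\qquad
e^{i\hbar a_{j+1}}=e^{-i\hbar a_{j-1}},\qquad
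F_{j-1}X_j=e^{i\hbar a_{j+1}}X_jF_{j-1}.
\end{equation}
For real $E$ put $\nu_1=\nu_2=\nu_3=-\nu_4=e^{E/2}$. Our linear system, for $\psi_j\in\mathcal G'$, is
\begin{equation}\label{eq:system}
F_j\psi_j=\nu_j\psi_{j+1},\qquad \psi_{j+2}=\psi_j.
\end{equation}
The equations with indices $j$ and $j+2$ coincide, so there are two equations for two unknowns.

\subsection{Rank-one relation}
\begin{lemma}\label{lem:jost}
If $\psi_1,\psi_2$ are tempered distributions solving \eqref{eq:system}, then $\psi_2(x)$ is a bounded smooth function with limits $u_\pm$ as $x\to\pm\infty$, and
\begin{equation}\label{eq:jost}
u_-\,\Xi(e^{E+i\pi a_4})=u_+\,\Xi(e^{E-i\pi a_4}).
\end{equation}
\end{lemma}
\begin{proof}
Let $K(x-x')$ be the kernel of $g(p)$, and put
\[
K_\pm(x)=\frac1{2\pi\hbar}\int_{\mathbb R\mp i0}\frac{e^{ipx/\hbar}\,dp}{e^{a_2p}-e^{-a_4p}}.
\]
Taking the residue at $p=0$, and moving the contours to $\Im p=\mp\pi$, we get
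\begin{equation}\label{eq:Kpm}
K_+-K_-=i/\hbar,\qquad K_\pm(x)=-e^{\mp i\pi a_4}e^{\pm x/2k}K(x).
\end{equation}
Hence $K_\pm$ and all their derivatives are bounded, and $K_\pm(x)\to0$ as $x\to\mp\infty$. We use the same letters for the convolution operators. The factors $e^{\pm x/2k}$ cancel in each term of the Fredholm series, so
\[
\det(1-e^EK_\pm f)=\Xi(e^{E\mp i\pi a_4}).
\]
These numbers are nonzero, because $\rho$ is positive and of trace class.

The first equation of \eqref{eq:system} gives $\psi_1=e^{E/2}f\psi_2$, an exponentially decaying distribution. The only real zero of $F_2(p)$ is the simple zero at $p=0$. So the second equation gives $\psi_2=u_-+e^EK_+f\psi_2$ with a constant $u_-$. Thus $\psi_2$ is smooth and bounded. It tends to $u_-$ at $-\infty$ and to $u_+=u_-+\frac i\hbar e^E\int f\psi_2\,dx$ at $+\infty$. By \eqref{eq:Kpm} and the formula for a rank-one perturbation of a Fredholm determinant,
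\[
\frac{\det(1-e^EK_-f)}{\det(1-e^EK_+f)}=1+\frac i\hbar e^E\int f\,(1-e^EK_+f)^{-1}1\,dx.
\]
Multiplying by $u_-$ gives \eqref{eq:jost}.
\end{proof}

\section{Parametrices}\label{sec:param}

For large $E$, the Fermi surface is close to a quadrilateral. Its $j$-th corner lies on the positive $x_j$-axis. Its $j$-th edge lies on the line $a_{j-1}x_{j-1}+a_jx_j=E$ and joins corners $j-1$ and $j$. In this section we attach a formal solution \eqref{eq:local} to each corner. We then show that neighbouring solutions agree on their common edge when the linear equations \eqref{eq:match} hold.

Throughout the section we work in the $j$-th representation and abbreviate
\[
a=a_j,\qquad q=q_j,\qquad \tilde y=y+i\pi ka,\qquad \zeta^r=e^{-ry/(ka)}.
\]
We set $\epsilon=\epsilon_j=1$ for odd $j$ and $\epsilon=\epsilon_j=0$ for even $j$.

\subsection{Waves on the edges}
For $z\in\mathbb C$ put
\begin{equation}
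\gamma_j^+(z)=a^{-1/2}\exp\Big(\frac{izy}{\hbar a}-\frac{ia_{j-1}\tilde y^2}{2\hbar a}\Big),\qquad
\gamma_j^-(z)=a^{-1/2}\exp\Big(\frac{izy}{\hbar a}+\frac{ia_{j+1}\tilde y^2}{2\hbar a}\Big).
\end{equation}
Then $\zeta^r\gamma_j^\pm(z)=\gamma_j^\pm(z+2\pi ir)$, and in $\mathcal G'$
\begin{align}
e^{a_{j-1}x_{j-1}}e^{a_jx_j}\gamma_j^+(z)&=e^z\gamma_j^+(z),\label{eq:eigen}\\
e^{-a_{j-1}x_{j-1}}\gamma_j^+(z)&=\exp\Big(\frac{i\omega_jz^2}{4\pi}-\frac z2+\frac{i\pi ka_{j-1}a_j}4-\frac{i\pi}4\Big)\gamma_{j-1}^-(z).\label{eq:fresnel}
\end{align}
The first identity follows by substitution. The second is the Fresnel integral for \eqref{eq:FT} when its left side has constant modulus, and it extends to all $z$ by analyticity.

A \emph{wave on edge $j$} is a multiple of some $\gamma_j^+(z)$, or equivalently of some $\gamma_{j-1}^-(z)$. By \eqref{eq:fresnel}, its modulus on the real line is proportional to $e^{-\theta y/a_j}$ in the $j$-th representation and to $e^{-\theta y/a_{j-1}}$ in the $(j-1)$-th, with the same real $\theta$. We call $\theta$ the \emph{rate} of the wave. A monomial maps waves on edge $j$ to waves on edge $j$ and shifts all their rates by one constant.

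\subsection{Quantum dilogarithm}
We use Faddeev's function in the normalization
\begin{equation}
\Phi_j(t)=\exp\int_{\mathbb R+i0}\frac{e^{ist}\,ds}{4s\sinh(\pi s)\sinh(\pi kas)},\qquad|\Im t|<\pi(1+ka).
\end{equation}
Put $\delta_j=\frac\pi{12}\big(ka+\frac1{ka}\big)$. Residue calculations give the standard relations
\begin{gather}
\frac{\Phi_j(t+i\pi ka)}{\Phi_j(t-i\pi ka)}=1+e^{-t},\qquad
\frac{\Phi_j(t+i\pi)}{\Phi_j(t-i\pi)}=1+e^{-t/(ka)},\label{eq:shift}\\
\log\Phi_j(t)+\log\Phi_j(-t)=\frac{it^2}{2\hbar a}+i\delta_j.\label{eq:refl}
\end{gather}
So $\Phi_j$ is meromorphic. In the half-plane $\Im t\ge-\pi(1+ka)$ its only singularity is a simple pole at $t=-i\pi(1+ka)$.

For $t>0$, move the contour upwards through horizontal lines that stay a fixed distance from the poles. This gives
\begin{equation}\label{eq:series}
\log\Phi_j(t)=\sum_{n\ge1}\frac{(-1)^ne^{-nt}}{2in\sin(\pi nka)}+\sum_{n\ge1}\frac{(-1)^ne^{-nt/(ka)}}{n(q^{n/2}-q^{-n/2})}.
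\end{equation}
By \eqref{eq:dioph}, both series converge absolutely for $\Re t>0$, so the formula holds in this half-plane.

We also need the value at $t_0=i\pi(ka-1)$. Comparing $\Phi_j(\pm t_0)$ with the residue at the first pole by \eqref{eq:shift}, we find $\Phi_j(t_0)/\Phi_j(-t_0)=ka$. Together with \eqref{eq:refl}, this gives
\begin{equation}\label{eq:special}
\Phi_j(t_0)=\sqrt{ka}\;e^{i\pi/4-i\delta_j}.
\end{equation}
The sign is fixed by continuity in $ka$ from $ka=1$.

\subsection{Solutions at the corners}
Let $\mathbb L_2=\mathbb L_3=\mathbb Z$ and $\mathbb L_4=\mathbb L_1=\mathbb Z+\frac12$, and put $z_r=E+2\pi ir$. Then $e^{z_r}=\nu_{j-1}\nu_j$ for $r\in\mathbb L_j$. For such $r$ define
\begin{equation}\label{eq:sigma}
\sigma_{j,r}=\Phi_j(\tilde y-i\pi\epsilon)^{\ell_j}\,\gamma_j^+(z_r),\qquad
\sigma'_{j,r}=\nu_{j-1}F_{j-1}^{-1}\sigma_{j,r}=\nu_j^{-1}e^{a_jx_j}\sigma_{j,r}.
\end{equation}
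The last equality follows from \eqref{eq:eigen} and \eqref{eq:shift}. These functions are holomorphic for $\Im y\ge0$, with one exception. For odd $j$, the function $\sigma'_{j,r}$ has a simple pole at $y=0$. By \eqref{eq:special}, its residue is $\sqrt k\,\mathcal N_j$ for every $r$, where
\begin{equation}\label{eq:N}
\mathcal N_j=\nu_{j-1}\exp\Big(\frac{i\pi}4-i\delta_j+\frac{i\pi ka_{j-1}a_j}4\Big).
\end{equation}

Introduce the power series
\begin{gather}
H_j(\zeta)=\exp\sum_{n\ge1}\frac{v_{j,n}\zeta^n}n,\qquad
P_j(X)=\exp\sum_{n\ge1}\frac{\ell_{j+1}(-1)^{n-1}X^n}{n(1-e^{i\hbar a_{j+1}n})},\\
P_j^\flat(X)=P_j(e^{i\hbar a_{j+1}}X)=(1+X)^{-\ell_{j+1}}P_j(X).\label{eq:flat}
\end{gather}
They converge in the unit disc by \eqref{eq:dioph}. For coefficients $c_{j,r}$, $r\in\mathbb L_j$, set
\begin{equation}\label{eq:local}
\psi^{(j)}_j=P_j^\flat(X_j)\sum_rc_{j,r}\sigma_{j,r},\qquad
\psi^{(j)}_{j\pm1}=P_j(X_j)\sum_rc_{j,r}\sigma'_{j,r}.
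\end{equation}
For the moment these are formal sums of the \emph{terms} $X_j^l\sigma_{j,r}$ and $X_j^l\sigma'_{j,r}$, $l\ge0$.

The pair \eqref{eq:local} solves \eqref{eq:system} for each $r$ and at each order in $X_j$. Indeed, by \eqref{eq:flat} and \eqref{eq:comm},
\[
F_jP_j^\flat(X_j)=P_j(X_j)e^{a_jx_j},\qquad F_{j-1}P_j(X_j)=P_j^\flat(X_j)F_{j-1},
\]
and the two equations reduce to the two expressions for $\sigma'_{j,r}$ in \eqref{eq:sigma}.

\subsection{Matching conditions}
Substituting \eqref{eq:series} and \eqref{eq:refl} into \eqref{eq:sigma}, we obtain expansions in waves on edges $j$ and $j+1$:
\begin{equation}\label{eq:expand}
\sigma_{j,r}=
\begin{cases}
P_{j-1}(X_{j-1})\,H_j(q^{\epsilon/2}\zeta)\,\gamma_j^+(z_r),&\Re y>0,\\[2pt]
P_{j+1}(X_{j+1})\,\beta_j\zeta^{-\epsilon/2}H_j(q^{-\epsilon/2}\zeta^{-1})^{-1}\,\gamma_j^-(z_r),&\Re y<0,
\end{cases}
\end{equation}
where
\begin{equation}
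\log\beta_j=i\ell_j\delta_j+\epsilon_j\Big(\frac{i\pi}2-\frac{i\pi}{4ka_j}\Big).
\end{equation}
The second line of \eqref{eq:expand} uses $e^{i\hbar a_{j+2}}=e^{-i\hbar a_j}$.

Suppose that $c_j(\zeta)=\sum_rc_{j,r}\zeta^r$ converges near $|\zeta|=1$. Define $c^\pm_{j,r}$ as the coefficients of
\begin{equation}\label{eq:cpm}
c_j^+(\zeta)=H_j(q^{\epsilon/2}\zeta)\,c_j(\zeta),\qquad
c_j^-(\zeta)=\beta_j\zeta^{-\epsilon/2}H_j(q^{-\epsilon/2}\zeta^{-1})^{-1}c_j(\zeta),
\end{equation}
expanded just inside and just outside the unit circle, respectively. Omitting the arguments of the $P$'s, the expansions of the two local solutions on edge $j$ are
\begin{align*}
\psi^{(j)}_{j}:&\ \ P_j^\flat P_{j-1}\sum_rc^+_{j,r}\gamma_j^+(z_r),&
\psi^{(j)}_{j-1}:&\ \ P_jP_{j-1}^\flat\sum_rc^+_{j,r}\nu_{j-1}e^{-a_{j-1}x_{j-1}}\gamma_j^+(z_r),\\
\psi^{(j-1)}_{j}:&\ \ P_{j-1}P_j^\flat\sum_rc^-_{j-1,r}\nu_je^{-a_jx_j}\gamma_{j-1}^-(z_r),&
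\psi^{(j-1)}_{j-1}:&\ \ P_{j-1}^\flat P_j\sum_rc^-_{j-1,r}\gamma_{j-1}^-(z_r).
\end{align*}
In the second line we used $F_{j-2}/\nu_{j-2}=F_j/\nu_j$. The $P$'s commute by \eqref{eq:comm}. Comparing the two lines by \eqref{eq:eigen} and \eqref{eq:fresnel} proves

\begin{lemma}\label{lem:match}
The expansions of $\psi^{(j)}$ and $\psi^{(j-1)}$ on edge $j$ coincide if
\begin{equation}\label{eq:match}
c^-_{j-1,r}=D_j(r)\,c^+_{j,r}\quad(r\in\mathbb L_j),\qquad
D_j(r)=\tau_j\exp\Big(\frac{i\omega_jz_r^2}{4\pi}-i\pi r\Big).
\end{equation}
Here $\log\tau_j=\frac{i\pi}4(ka_{j-1}a_j-1)$ for $j=2,3,4$, and $\log\tau_1=\frac{i\pi}4(ka_4a_1-1)+i\pi$.
\end{lemma}

\section{Gluing the parametrices}\label{sec:glue}

We now build an exact solution. From each local solution we remove the waves that grow away from its corner, and then we add the four remainders. The outcome is the following statement, in which $\omega_*=\min_j\omega_j$.

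\begin{lemma}\label{lem:glue}
Let $E$ be sufficiently large. Suppose that $c_{j,r}=O(e^{-\omega_*E|r|/4})$ as $|r|\to\infty$ and that \eqref{eq:match} holds for all $j$. Then \eqref{eq:system} has a tempered solution with
\begin{equation}\label{eq:upm}
u_+=-i\mathcal N_1\,c_1(1),\qquad u_-=-i\mathcal N_3\,c_3(1),
\end{equation}
where $c_j(1)=\sum_rc_{j,r}$.
\end{lemma}

\subsection{Regularization}
Let $h$ be a finite linear combination of functions $W\sigma_{j,r}$, with $W$ monomials and $j$ fixed. It is holomorphic in some upper half-plane and grows at most exponentially in horizontal strips there. Integration along a high horizontal line therefore defines an element of $\mathcal G'$, compatibly with the action of monomials. For the terms of \eqref{eq:local}, the line can be lowered to $\mathbb R+i0$.

By \eqref{eq:expand}, $h$ has an expansion $h^+$ in waves on edge $j$ for $\Re y>0$, with rates tending to $+\infty$. It has an expansion $h^-$ in waves on edge $j+1$ for $\Re y<0$, with rates tending to $-\infty$. Let $\Pi$ keep the waves of negative rate and discard the others. Define
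\begin{equation}
\reg h=h-\Pi h^+-(1-\Pi)h^-.
\end{equation}
Only finitely many waves are subtracted, and each is regarded as a function on the whole line. The map $\reg$ is linear, and for a monomial $W$
\begin{equation}\label{eq:regcomm}
W\reg h=\reg(Wh)+[\Pi,W]h^+-[\Pi,W]h^-.
\end{equation}
The commutator $[\Pi,W]$ annihilates all waves whose rates lie outside a bounded interval depending on $W$.

\subsection{Estimates}
Let $h$ be one of the terms $X_j^l\sigma_{j,r}$, $X_j^l\sigma'_{j,r}$. Let $h_0$ be its polar part on the real axis. This is $\sqrt k\,\mathcal N_j/(y+i0)$ for $h=\sigma'_{j,r}$ with odd $j$, and zero otherwise. Let $\|h\|$ be the sum of three quantities: the moduli at $y=1$ of all waves of $h^+$, the moduli at $y=-1$ of all waves of $h^-$, and $\sup_{-1\le y\le1}|h-h_0|$. We claim that
\begin{equation}\label{eq:est}
\|h\|\le M_E\,M^{\,l+|r|}e^{-lE/a_j},
\end{equation}
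where $M$ does not depend on $E,l,r$, and $M_E$ does not depend on $l,r$.

Up to a sign, $X_j^l$ replaces $y$ by $y+i\hbar l$. For $-1\le y\le1$, the shifted functions $\gamma_j^\pm(z_r)$ satisfy a bound of the form \eqref{eq:est} by inspection. The remaining factors in \eqref{eq:expand}, and their analogues for $\sigma'_{j,r}$, are absolutely convergent series at $\Re y=\pm1$. The moduli of their terms do not depend on $\Im y$. This bounds the first two quantities. For the third, the second relation in \eqref{eq:shift} shows that each shift by $2\pi i$ multiplies $\Phi_j(t)$ by a factor of modulus at most $1+e^{1/(ka_j)}$ when $|\Re t|\le1$. Starting from $l=1$, where there is no pole, this gives the bound for all $l\ge1$. For $l=0$, the term is $\zeta^r$ times a fixed function, and the bound is immediate. This proves \eqref{eq:est}.

Next,
\begin{equation}\label{eq:sup}
\sup_{y\in\mathbb R}|\reg h-h_0|\le\|h\|+|h_0(1)|.
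\end{equation}
Indeed, the waves of $\Pi h^+$ increase in modulus, so on $y\le1$ they are bounded by their values at $1$. The waves of $(1-\Pi)h^-$ do not increase, so on $y\ge-1$ they are bounded by their values at $-1$. On $y\ge1$ we have $h-\Pi h^+=(1-\Pi)h^+$, whose waves do not increase. On $y\le-1$ we have $h-(1-\Pi)h^-=\Pi h^-$, whose waves increase.

The $l$-th coefficients of $P_j$ and $P_j^\flat$ are $O(2^l)$. Take $E$ so large that $2Me^{-E/a_j}<1$ for all $j$ and $Me^{-\omega_*E/4}<1$. Then the bounds \eqref{eq:est} and \eqref{eq:sup}, multiplied by the coefficients in \eqref{eq:local}, are summable over $l$ and $r$. Applying $\reg$ term by term, we obtain tempered distributions
\begin{equation}\label{eq:global}
\psi_i=\sum_{j=1}^4\reg\psi_i^{(j)},\qquad i=1,2.
\end{equation}
In the $j$-th representation, the $j$-th summand is a bounded function, except that $\sqrt k\,\mathcal N_jc_j(1)/(y+i0)$ is added when $i=2$ and $j$ is odd.

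\subsection{The equation and the limiting values}
Pair \eqref{eq:regcomm} with a fixed element of $\mathcal G$. For waves with rates in a bounded interval, this pairing is at most a constant times the modulus of the wave at $y=\pm1$. So the two commutator terms are absolutely summable over the terms $h$ of $\psi_i^{(j)}$. The left side is absolutely summable by \eqref{eq:sup}. Hence so is $\reg(Wh)$.

Now sum over $j$. On edge $j$ we obtain $[\Pi,W]$ applied to the difference of the expansions of $\psi_i^{(j)}$ and $\psi_i^{(j-1)}$. This vanishes by Lemma~\ref{lem:match}. Therefore $W\psi_i=\sum_j\reg(W\psi_i^{(j)})$. Since $F_i$ is a finite linear combination of monomials,
\[
F_i\psi_i-\nu_i\psi_{i+1}=\sum_j\reg\big(F_i\psi_i^{(j)}-\nu_i\psi_{i+1}^{(j)}\big).
\]
Absolute convergence allows us to group each summand by $r$ and by powers of $X_j$. Every group vanishes, because \eqref{eq:local} is a formal solution. Thus \eqref{eq:global} solves \eqref{eq:system}.

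By Lemma~\ref{lem:jost} the limits $u_\pm$ exist. We compute them by averaging $\psi_2(x)$ against a normalized Gaussian centered at $T\to\pm\infty$. For even $j$, each $\reg h$ is a sum of a function vanishing at infinity and finitely many waves of rate zero. Such waves have constant modulus and a nondegenerate quadratic phase, so their averages tend to zero. Since the series converges uniformly, even corners contribute nothing. For odd $j$, the bounded part contributes nothing by the Riemann--Lebesgue lemma. Finally, \eqref{eq:FT} transforms $\sqrt k/(y+i0)$ into $-i\mathbf 1_{x>0}$ when $j=1$, and into $-i\mathbf 1_{x<0}$ when $j=3$. This gives \eqref{eq:upm} and completes the proof of Lemma~\ref{lem:glue}.

\section{Free fermions and the combinatorial expansion}\label{sec:fock}

In this section we solve the matching conditions by the traces \eqref{eq:trace}. At $\zeta=1$, two of these traces become values of the Fourier series $\mathcal R$, see \eqref{eq:cR}. This leads to Theorem~\ref{thm:main}.

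\subsection{Solution of the matching conditions}
For $n\in\frac12\mathbb Z$, let $\mathcal F_n$ be a copy of $\Lambda$ in which $|\lambda\rangle$ is identified with the set $\{\lambda_i-i+\frac12+n\}_{i\ge1}$. Let $\hat n$ act on $\mathcal F_n$ as $n$, and let $\mathsf T^s:\mathcal F_n\to\mathcal F_{n+s}$ be the identity of $\Lambda$. The fermion $\chi_r:\mathcal F_n\to\mathcal F_{n-1}$ removes $r$ from the set, with sign $(-1)^{i-1}$ if $r$ is its $i$-th largest element, and gives zero if $r$ is absent. The boson--fermion correspondence \cite{MJD} reads
\begin{equation}\label{eq:boson}
\chi(\zeta)=\sum_r\chi_r\zeta^r=\mathsf T^{-1}\zeta^{\hat n-1/2}\,\Gamma_-\big((-\zeta^{-m})_m\big)\,\Gamma_+\big((\zeta^m)_m\big).
\end{equation}

To edge $j$ we assign the diagonal operator that acts on $\mathcal F_n$ by
\begin{gather}
\hat D_j|\lambda\rangle=d_j(n)\,(-e^{-\omega_jz_n})^{|\lambda|}e^{-2\pi i\omega_j\ct(\lambda)}|\lambda\rangle,\label{eq:Dhat}\\
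d_j(n)=\tau_j^n\exp\Big(\frac{\omega_j}{24\pi^2}(z_n^3+\pi^2z_n)-\frac{i\pi n^2}2\Big).
\end{gather}
Powers of $\tau_j$ and $\beta_j$ are defined by the logarithms fixed above. We have $d_j(n)/d_j(n-1)=D_j(n-\frac12)$, and the $\lambda$-dependent factor in \eqref{eq:Dhat} equals
$\prod_iD_j(\lambda_i-i+\frac12+n)/D_j(-i+\frac12+n)$.
So $\hat D_j$ is a normalized product of $D_j(r)$ over the set, and
\begin{equation}\label{eq:chiD}
\chi_r\hat D_j=D_j(r)\hat D_j\chi_r.
\end{equation}

To corner $j$ we assign, with $\mathbf v_j^\pm=(q_j^{\pm\epsilon_jm/2}v_{j,m})_m$, the operators
\begin{equation}
U_j=\Gamma_-(\mathbf v_j^+)\Gamma_+(\mathbf v_j^-)\,\mathsf T^{\epsilon_j/2}\beta_j^{-\hat n},\qquad
U_j(\zeta)=\Gamma_-(\mathbf v_j^+)\chi(\zeta)\Gamma_+(\mathbf v_j^-)\,\mathsf T^{\epsilon_j/2}\beta_j^{-\hat n}.
\end{equation}
Both are normally ordered, so their matrix elements are finite sums. From $[\alpha_m,\alpha_{-m}]=m$ we get the identities of matrix elements
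\begin{equation}\label{eq:chiU}
\begin{aligned}
\chi(\zeta)U_j&=H_j(q_j^{\epsilon_j/2}\zeta)\,U_j(\zeta),&&|\zeta|<1,\\
U_j\chi(\zeta)&=\beta_j\zeta^{-\epsilon_j/2}H_j(q_j^{-\epsilon_j/2}\zeta^{-1})^{-1}\,U_j(\zeta),&&|\zeta|>1.
\end{aligned}
\end{equation}

Define $c_j(\zeta)$ by replacing $U_j$ with $U_j(\zeta)$ in the product $\hat D_1U_1\hat D_2U_2\hat D_3U_3\hat D_4U_4$ and taking the trace:
\begin{equation}\label{eq:trace}
c_j(\zeta)=\sum_{n\in\mathbb Z}\Tr_{\mathcal F_n}\big(\hat D_1U_1\cdots\hat D_jU_j(\zeta)\cdots\hat D_4U_4\big).
\end{equation}
The total shift of $n$ is $\frac12+\frac12-1=0$. The operators $\hat D_1,\hat D_4$ act at integer $n$, and $\hat D_2,\hat D_3$ at half-integer $n$. So the powers of $\zeta$ in $c_j$ lie in $\mathbb L_j$.

We regard \eqref{eq:trace} as a sum over $n$ and four partitions. By \eqref{eq:boson}, the insertion changes the parameters of $\Gamma_-$ by $-\zeta^{-m}$ and those of $\Gamma_+$ by $\zeta^m$. For $E>0$ and $|\log|\zeta||\le\omega_*E/4$, the bound \eqref{eq:HSbound} with $s_j=e^{-\omega_jE/2}$ remains uniformly finite. Moreover $|d_j(n)|=O(e^{-\omega_jEn^2/2})$. So the sum converges absolutely and uniformly on this annulus, and $c_{j,r}=O(e^{-\omega_*E|r|/4})$.

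Multiply \eqref{eq:trace} by the factors in \eqref{eq:cpm} and extract coefficients by integrating over circles. By \eqref{eq:chiU}, $c^+_{j,r}$ is the trace of the original product with $\chi_r$ inserted just to the right of $\hat D_j$. Likewise, $c^-_{j-1,r}$ is the trace with $\chi_r$ inserted just to the left of $\hat D_j$. Since $\chi_r$ sends distinct basis vectors to distinct signed basis vectors or to zero, the two sums can be compared term by term. Then \eqref{eq:chiD} gives \eqref{eq:match}. Hence the coefficients \eqref{eq:trace} satisfy the hypotheses of Lemma~\ref{lem:glue}.

\subsection{Values at $\zeta=1$}
Put $V_j=\Gamma_-(\mathbf v_j)\Gamma_+(\mathbf v_j)$. Its matrix elements are the sums over $\xi$ in \eqref{eq:Z}. For odd $j$ we have $\ell_j=1$, so $v^+_{j,m}-v^-_{j,m}=1$. By \eqref{eq:boson}, inserting $\chi(1)$ therefore exchanges $\mathbf v_j^+$ and $\mathbf v_j^-$:
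\begin{equation}\label{eq:flip}
U_j=q_j^{L/2}V_jq_j^{-L/2}\,\mathsf T^{1/2}\beta_j^{-\hat n},\qquad
U_j(1)=q_j^{-L/2}V_jq_j^{L/2}\,\mathsf T^{-1/2}\beta_j^{-\hat n}.
\end{equation}

We treat $c_1(1)$ and $c_3(1)$ together, with $\eta=1$ for the first and $\eta=-1$ for the second. In the $n$-th term, $\hat D_1,\hat D_4$ act on $\mathcal F_n$ and $\hat D_2,\hat D_3$ act on $\mathcal F_{n'}$, where $n'=n+\eta/2$. Set
\[
\mu=z_n+i\pi\eta a_4=z_{n'}-i\pi\eta a_2.
\]
The powers of $q_1$ and $q_3$ in \eqref{eq:flip} combine with the edge weights as follows:
\begin{align*}
e^{-\omega_1z_n}q_1^{-\eta/2}&=e^{-\omega_1\mu},&e^{-\omega_2z_{n'}}q_1^{\eta/2}&=e^{-\omega_2\mu},\\
e^{-\omega_3z_{n'}}q_3^{\eta/2}&=e^{-\omega_3\mu},&e^{-\omega_4z_n}q_3^{-\eta/2}&=e^{-\omega_4\mu}.
\end{align*}
So the sum over partitions is $\mathcal Z(\mu)$. It is multiplied by the scalar
\begin{equation}\label{eq:scalar}
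d_1(n)d_4(n)\,d_2(n')d_3(n')\,(\beta_3\beta_4)^{-n}(\beta_1\beta_2)^{-n'}.
\end{equation}

To evaluate this scalar, put $\varsigma=\frac1{ka_1}+\frac1{ka_3}$. Then
\[
\omega_1+\omega_4=\frac\varsigma{a_4},\quad
\omega_2+\omega_3=\frac\varsigma{a_2},\quad
8\pi^2C=\frac\varsigma{a_2a_4},\quad
24B_0=k\ell-\varsigma-\frac\ell{ka_2a_4}.
\]
The four polynomials $\frac{\omega_j}{24\pi^2}(z^3+\pi^2z)$ add up to
\[
\frac C3(\mu^3+\pi^2\mu)-\frac{\varsigma\mu}8-\frac{i\pi\eta\varsigma(a_2-a_4)}{24}.
\]
For the other factors we use
\[
e^{-i\pi(n^2+n'^2)}=(-1)^ne^{-i\pi/4},\qquad
\sum_j(\log\tau_j-\log\beta_j)=2\pi i\Big(B_0+\frac\varsigma8\Big)-i\pi.
\]
Since $2\pi in=\mu-E-i\pi\eta a_4$, the scalar \eqref{eq:scalar} equals $e^{J(\mu)}\,\mathcal M\,e^{\eta\vartheta/2}$, where
\begin{gather*}
\mathcal M=e^{-(B_0+\varsigma/8)E-i\pi/4},\\
\vartheta=-2\pi ia_4\Big(B_0+\frac\varsigma8\Big)-\frac{i\pi\varsigma(a_2-a_4)}{12}+\log\tau_2+\log\tau_3-\log\beta_1-\log\beta_2.
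\end{gather*}
Summation over $n$ gives
\begin{equation}\label{eq:cR}
c_1(1)=\mathcal Me^{\vartheta/2}\,\mathcal R(e^{E+i\pi a_4}),\qquad
c_3(1)=\mathcal Me^{-\vartheta/2}\,\mathcal R(e^{E-i\pi a_4}).
\end{equation}

The first two terms of $\vartheta$ add up to $i(\ell\delta_2-\delta_1-\delta_3)$. Using $\frac\pi{4ka_1}=3\delta_1-\frac{\pi ka_1}4$, we find
\[
\vartheta=i\delta_1-i\delta_3+\frac{i\pi k}4(\ell a_2-a_1)-i\pi.
\]
Now $a_2a_3-a_4a_1=\ell a_2-a_1$ and $\nu_2=-\nu_4$. Comparison with \eqref{eq:N} yields
\begin{equation}\label{eq:cancel}
e^\vartheta=\mathcal N_3/\mathcal N_1.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:main}}
By \eqref{eq:upm}, \eqref{eq:cR} and \eqref{eq:cancel}, the limits $u_\pm$ equal $\mathcal R(e^{E\pm i\pi a_4})$ up to a common nonzero factor. Lemma~\ref{lem:jost} then gives
\[
\frac{\mathcal R}{\Xi}(e^{E+i\pi a_4})=\frac{\mathcal R}{\Xi}(e^{E-i\pi a_4})
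\]
for all large real $E$. By the identity theorem, the meromorphic function $\mathcal R/\Xi$ on $|\kappa|>1$ is invariant under rotation by $2\pi a_4$. Since $a_4$ is irrational, this function is constant. As $\mu\to+\infty$ along the real axis, $\mathcal R(e^\mu)\sim e^{J(\mu)}$ and $\Xi(e^\mu)>0$. So the constant is positive, and we call it $e^{-A}$. This proves \eqref{eq:main}.

Taking the coefficient of $\kappa^N$ and unfolding the sum over $n$, we get
\[
Z(N)=\frac{e^A}{2\pi i}\int_{1-i\infty}^{1+i\infty}e^{J(\mu)-N\mu}\mathcal Z(\mu)\,d\mu.
\]
By \eqref{eq:HSbound} we may integrate term by term, which gives \eqref{eq:airy}. \qed

\section{Resonant charges}\label{sec:res}

This section deduces Theorem~\ref{thm:res} from \eqref{eq:airy}. We first get uniform estimates on a large set of non-resonant charges near the given ones, and then carry them to $t=0$ by analyticity.

All quantities now depend on $t$ through the charges $(a_1+t,a_2+t)$. Put $m=\sqrt{N/C(0)}$ and $\Delta_N=\{t\in\mathbb C:|t|\le N^{-2}\}$. Below, $N$ is large and $N\le N'\le2N$. For a fixed $R'>0$ define
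\begin{equation}
\mathsf Z_N(t)=\frac{Z(N;t)}{\mathsf A(N;t)},\qquad
\mathsf S_N(t)=\sum_{d\cdot\omega(0)\le R'}\mathcal Z_d(t)\frac{\mathsf A(N+d\cdot\omega(t);t)}{\mathsf A(N;t)}.
\end{equation}
The asymptotics of the Airy function give, uniformly for $t\in\Delta_N$ and bounded complex $w$,
\begin{equation}\label{eq:Aias}
\frac{\mathsf A(N';t)}{\mathsf A(N';0)}=1+o(1),\qquad
\frac{(-\partial_N)^i\mathsf A(N+w;t)}{\mathsf A(N;t)}=m^ie^{-wm}(1+o(1)).
\end{equation}

\subsection{Dependence on the charges}
The Fredholm expansion and Andr\'eief's identity give
\[
Z(N;t)=\frac1{N!^2(2\pi\hbar)^N}\int\prod_{i=1}^Nf(x_i)g(p_i)\,\big|\det\big(e^{ix_ip_j/\hbar}\big)\big|^2\,d^Nx\,d^Np.
\]
As a function of $t$, this is the Laplace transform of a positive measure. So it is holomorphic near $0$, satisfies $|Z(N;t)|\le Z(N;\Re t)$, and is log-convex for real $t$.

Fix two non-resonant values of $t$ on each side of $0$. At these values $\log Z(N;t)=O(N^{3/2})$ by \eqref{eq:airy}. By convexity, $\partial_t\log Z(N;t)=O(N^{3/2})$ on a fixed real interval around $0$. Hence $Z(N';t)/Z(N';0)$ is bounded for complex $|t|\le N^{-3/2}$. The Schwarz lemma and \eqref{eq:Aias} now give
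\begin{equation}\label{eq:flatZ}
\mathsf Z_{N'}(t)=\mathsf Z_{N'}(0)(1+o(1))\quad\text{uniformly on }\Delta_N.
\end{equation}

Let $G_N$ be the set of real $t$ with $|t|\le N^{-2}/2$ such that
\[
\Big|\sin\frac{\pi n}{ka_j(t)}\Big|\ge N^{-5}n^{-2}\quad\text{for all }j\text{ and all }n\ge1.
\]
The excluded part of the interval has length $O(N^{-5})$, and all points of $G_N$ are non-resonant. On $G_N$, formulas \eqref{eq:HS} and \eqref{eq:HSbound} with $s_j=N^{-6}$ give $\mathcal Z_d=O(N^{12(d_1+\dots+d_4)})$ uniformly in $d$. Since $\Ai'(x)/\Ai(x)\le-\sqrt x$ for $x>0$, we also have $\mathsf A(N'+w;t)/\mathsf A(N';t)\le e^{-wm/2}$ for all $w\ge0$. Therefore \eqref{eq:airy} yields
\begin{equation}\label{eq:onG}
\mathsf Z_{N'}(t)=e^{A(t)}\big(\mathsf S_{N'}(t)+O(e^{-R'm/3})\big),\qquad\mathsf S_{N'}(t)=1+o(1),\qquad t\in G_N.
\end{equation}
In particular $\mathsf Z_N/\mathsf Z_{N'}=1+o(1)$ on $G_N$, and by \eqref{eq:flatZ} on all of $\Delta_N$.

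To eliminate $A(t)$, consider
\[
h(t)=\mathsf S_N(t)-\frac{\mathsf Z_N(t)}{\mathsf Z_{N'}(t)}\,\mathsf S_{N'}(t).
\]
For some integer $P$ depending on $R'$, the function $t^Ph(t)$ is holomorphic and uniformly bounded on $\Delta_N$. By \eqref{eq:onG} it is $O(e^{-R'm/3})$ on $G_N$.

We use the two-constants theorem in the following form; see \cite[Chapters 4--5]{Ran}. There is an absolute constant $\gamma\in(0,\frac13)$ with this property. If a holomorphic function on the unit disc has modulus at most $1$, and at most $\varepsilon\le1$ on a closed subset of $[-\frac12,\frac12]$ of length at least $\frac12$, then its modulus is at most $\varepsilon^{3\gamma}$ on $|t|\le\frac12$. After rescaling, this and Cauchy's estimates show that each fixed Laurent coefficient of $h$ at $0$ satisfies
\begin{equation}\label{eq:laurent}
[t^i]h=O\big(N^{O(1)}e^{-\gamma R'm}\big).
\end{equation}

\subsection{Cancellation of poles and the expansion}
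Every Laurent coefficient of $\mathcal Z^{[w]}(\mu;t)$ is $e^{-w\mu}$ times a polynomial in $\mu$. The contribution of $\mathcal Z^{[w]}$ to $\mathsf S_N$ is
\[
\frac1{2\pi i\,\mathsf A(N;t)}\int_{e^{-i\pi/3}\infty}^{e^{i\pi/3}\infty}e^{J(\mu;t)-N\mu}\mathcal Z^{[w]}(\mu;t)\,d\mu.
\]
It is holomorphic at $t=0$ whenever $\mathcal Z^{[w]}$ is. By \eqref{eq:Aias}, its Laurent coefficients are $O(N^{O(1)}e^{-wm})$.

Suppose that some $\mathcal Z^{[w]}$ has a pole, and take the smallest such $w$. Then $w>0$. Let its leading term be $t^{-i}Y(\mu)e^{-w\mu}$, with $i\ge1$ and $Y\ne0$. Choose $R'>w/\gamma$ and $N'=2N$. By \eqref{eq:Aias}, $[t^{-i}]\mathsf S_N\sim Y(m)e^{-wm}$. The polar coefficients of $\mathsf S_{2N}$ are $O(N^{O(1)}e^{-\sqrt2wm})$, and the Taylor coefficients of $\mathsf Z_N/\mathsf Z_{2N}$ are $O(N^{O(1)})$. Thus $[t^{-i}]h\sim Y(m)e^{-wm}$, which contradicts \eqref{eq:laurent}. So all the poles cancel.

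It follows that
\[
\mathsf S_N(0)=\sum_{w\le R'}\frac{Y_w(-\partial_N)\mathsf A(N+w)}{\mathsf A(N)}=1+o(1).
\]
Apply \eqref{eq:laurent} with $i=0$ and $N'=N+1$. It shows that consecutive terms of the positive sequence $\mathsf Z_N(0)/\mathsf S_N(0)$ have ratio $1+O(N^{O(1)}e^{-\gamma R'm})$. The sequence therefore converges to a positive limit $e^A$, with an error of the same form. This limit equals $\lim\mathsf Z_N(0)$, so it does not depend on $R'$. Finally take $R'>R/\gamma$. The terms with $R<w\le R'$ are $O(e^{-Rm})$, and we obtain \eqref{eq:asympt}. This proves Theorem~\ref{thm:res}. \qed

\section{Discussion}\label{sec:disc}

\subsection{The constant}
Relation \eqref{eq:jost} does not see the normalization of $\Xi$. Theorem~\ref{thm:main} expresses $e^{-A}$ as a convergent Airy series, but we have not identified it with the combination of constant map functions conjectured in \cite[(1.12)]{Nos15}.

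\subsection{Resonant and complex charges}
At resonant charges we have proved that the expansion is asymptotic, and its convergence is not addressed. At the superconformal point, a direct comparison of the polynomials $Y_w$ with \cite{HMMO} would explain how the Nekrasov--Shatashvili terms arise from colliding worldsheet instantons. Real masses correspond to complex $a_j$. The framing factors in \eqref{eq:Z} then no longer have modulus one, and our convergence argument does not apply.

\subsection{Other quivers}
The perturbation in \eqref{eq:Kpm} has rank one because the poles of $g$ are simple. For a general circular quiver it has higher rank. We expect the corresponding formula to involve traces with several fermion insertions.

\begin{thebibliography}{ADKMV}
\small
\bibitem[ADKMV]{ADKMV} M. Aganagic, R. Dijkgraaf, A. Klemm, M. Mari\~no, C. Vafa, \emph{Topological strings and integrable hierarchies}, arXiv:hep-th/0312085.
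\bibitem[AKMV]{AKMV} M. Aganagic, A. Klemm, M. Mari\~no, C. Vafa, \emph{The topological vertex}, arXiv:hep-th/0305132.
\bibitem[BGPS]{BGPS} P. Benetti Genolini, J. P. Gauntlett, J. Park, J. Sparks, \emph{Localizing the M-theory path integral: membrane instantons}, arXiv:2611.23369.
\bibitem[BKT]{BKT} B. Boldis, G. P. Korchemsky, A. Testa, \emph{Wilson loops in ABJM theory reloaded}, arXiv:2512.02119; \emph{Bootstrapping ABJM theory}, arXiv:2602.10196.
\bibitem[Bri]{Bri} M. Brion, \emph{Points entiers dans les poly\`edres convexes}, Ann. Sci. \'Ecole Norm. Sup. 21 (1988), 653--663.
\bibitem[Fad]{Fad} L. D. Faddeev, \emph{Discrete Heisenberg--Weyl group and modular group}, Lett. Math. Phys. 34 (1995), 249--254.
\bibitem[FHM]{FHM} H. Fuji, S. Hirano, S. Moriyama, \emph{Summing up all genus free energy of ABJM matrix model}, arXiv:1106.4631.
\bibitem[Gav]{Gav} P. Gavrylenko, \emph{Riemann--Hilbert problems, Fredholm determinants, explicit combinatorial expansions, and connection formulas for the general $q$-Painlev\'e III$_3$ tau functions}, arXiv preprint, January 2025.
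\bibitem[GHM]{GHM} A. Grassi, Y. Hatsuda, M. Mari\~no, \emph{Topological strings from quantum mechanics}, arXiv:1410.3382.
\bibitem[HMMO]{HMMO} Y. Hatsuda, M. Mari\~no, S. Moriyama, K. Okuyama, \emph{Non-perturbative effects and the refined topological string}, arXiv:1306.1734.
\bibitem[HMO]{HMO} Y. Hatsuda, S. Moriyama, K. Okuyama, \emph{Instanton effects in ABJM theory from Fermi gas approach}, arXiv:1211.1251.
\bibitem[HO]{HO} Y. Hatsuda, K. Okuyama, \emph{Probing non-perturbative effects in M-theory}, arXiv:1407.3786.
\bibitem[HY]{HY} K. Hristov, A. M. Yetkin, \emph{Instantons from geometry in M2-brane sphere partition functions}, arXiv:2611.07186.
\bibitem[JP]{JP} R. Jost, A. Pais, \emph{On the scattering of a particle by a static potential}, Phys. Rev. 82 (1951), 840--851.
\bibitem[KM]{KM} R. Kashaev, M. Mari\~no, \emph{Operators from mirror curves and the quantum dilogarithm}, arXiv:1501.01014.
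\bibitem[KWY]{KWY} A. Kapustin, B. Willett, I. Yaakov, \emph{Exact results for Wilson loops in superconformal Chern--Simons theories with matter}, arXiv:0909.4559.
\bibitem[M2]{M2} \emph{M2-brane $S^3/\mathbb Z_k$ instantons in mass deformed ABJM}, arXiv:2612.15410.
\bibitem[Mac]{Mac} I. G. Macdonald, \emph{Symmetric Functions and Hall Polynomials}, 2nd ed., Oxford University Press, 1995.
\bibitem[MJD]{MJD} T. Miwa, M. Jimbo, E. Date, \emph{Solitons}, Cambridge University Press, 2000.
\bibitem[MP]{MP} M. Mari\~no, P. Putrov, \emph{ABJM theory as a Fermi gas}, arXiv:1110.4066.
\bibitem[Nos15]{Nos15} T. Nosaka, \emph{Instanton effects in ABJM theory with general R-charge assignments}, arXiv:1512.02862.
\bibitem[Nos24]{Nos24} T. Nosaka, \emph{Large $N$ expansion of mass deformed ABJM matrix model: M2-instanton condensation and beyond}, arXiv:2401.11484.
\bibitem[ORV]{ORV} A. Okounkov, N. Reshetikhin, C. Vafa, \emph{Quantum Calabi--Yau and classical crystals}, arXiv:hep-th/0309208.
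\bibitem[Ran]{Ran} T. Ransford, \emph{Potential Theory in the Complex Plane}, Cambridge University Press, 1995.
\bibitem[TW]{TW} C. A. Tracy, H. Widom, \emph{Proofs of two conjectures related to the thermodynamic Bethe ansatz}, Comm. Math. Phys. 179 (1996), 667--680.
\end{thebibliography}

\end{document}
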